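\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hd}{\mathcal{H}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Partial transport without the Ma-Trudinger-Wang condition]{Free boundary regularity in the optimal partial transport problem without the Ma-Trudinger-Wang condition}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study the optimal partial transport problem at points where the source and target densities are both smooth and positive. For a general class of costs, which contains the squared distance on every complete Riemannian manifold, we prove that the optimal map is bi-Lipschitz near the free boundary. Where the densities differ, the free boundary has locally finite $\Hd^{n-1}$ measure and is smooth outside a rectifiable set on which the inactive region has density zero. No Ma-Trudinger-Wang condition, convexity, or assumption on the cut locus is needed. On every closed manifold of dimension two or three, the whole free boundary is a smooth hypersurface for an open and dense set of densities.
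\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a smooth Riemannian manifold without boundary, of dimension $n\geq 2$, and let $f,g\in L^1(M)$ be non-negative and compactly supported. A partial plan is a non-negative measure $\gamma$ on $M\times M$ whose marginals are at most $f$ and $g$. Given a cost $c$ and a number
$$\|f\wedge g\|_{L^1}<m\leq \min\{\|f\|_{L^1},\|g\|_{L^1}\},$$
the optimal partial transport problem is to minimize $\int c\,d\gamma$ among partial plans of mass $m$. We write $f_m,g_m$ for the marginals of a minimizer. By the duality theory of Caffarelli and McCann \cite{CM}, this is a double obstacle problem for an equation of Monge-Amp\`ere type. There are a number $\lambda>0$ and two conjugate potentials $0\leq w\leq u\leq\lambda$ such that mass is left behind only on the first, and demand is left unmet only on the second, of the contact sets
$$K:=\{u=0\}=\{w=0\},\qquad K^*:=\{u=\lambda\}=\{w=\lambda\}.$$
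The free boundaries are $\partial K$ and $\partial K^*$. By symmetry it suffices to discuss $\partial K$.

The existing regularity theory concerns the part of $\partial K$ which lies outside the target. For the quadratic cost and strictly convex domains, $C^{1,\alpha}$ regularity is due to Caffarelli and McCann \cite{CM} when the domains are separated. Figalli \cite{Fi} and Indrei \cite{In} treated overlapping domains away from the common region, and Chen, Liu, and Wang \cite{CLW} proved $C^{2,\alpha}$ regularity for uniformly convex domains. Chen and Indrei \cite{CI} obtained $C^{1,\alpha}$ regularity for $c$-convex targets and costs satisfying the Ma-Trudinger-Wang (MTW) condition of \cite{MTW}. On manifolds they proved semiconvexity when the target is $c$-convex and avoids the cut locus of the source. They then proposed to build a full regularity theory, on the sphere and eventually on more general manifolds, from the work of Loeper and Villani \cite{LV} on targets which are positive everywhere.

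For such targets all of $\partial K$ lies where $g>0$, and none of the above results applies. Moreover, an approach through the global regularity of optimal maps can reach only very special manifolds. The weak MTW condition gives H\"older continuity of optimal maps \cite{OA}, but it is also necessary for their continuity, and it fails as soon as one sectional curvature is negative \cite{Lo}. In general one knows only that the map is smooth outside a closed null set, by De Philippis and Figalli \cite{DF}. That set could contain the whole free boundary, across which $f_m$ is not even continuous.

Our aim is to show that these obstructions do not reach the free boundary. We work with a class $\mathcal C$ of costs (Definition \ref{class}) which involves no curvature condition and contains $d^2/2$ on every complete manifold.

\begin{thm}\label{map} (Lipschitz regularity of the map)
Let $c\in\mathcal C$ and $x_0\in K$, and assume that $f$ and $g$ are smooth and positive near $x_0$. Then $u$ and $w$ are $C^{1,1}$ in a neighborhood $V$ of $x_0$. Over $V$, every optimal plan is induced by a bi-Lipschitz map $T$, which is the identity on $K$ and is smooth off $K$. Moreover, $f-f_m=(f-g)\chi_K$ in $V$.
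\end{thm}

Nothing is assumed about the densities away from $x_0$, so their supports may have any shape. The regularity is optimal, since $\det DT$ jumps from $1$ to $f/g$ across the free boundary.

\begin{thm}\label{fb} (Regularity of the free boundary)
In the setting of Theorem \ref{map} we have $f(x_0)>g(x_0)$, unless $f-g$ and $\nabla(f-g)$ both vanish at $x_0$. If $f(x_0)>g(x_0)$, then in a neighborhood of $x_0$ the free boundary $\partial K$ has finite $\Hd^{n-1}$ measure, and there is a relatively closed set $\Sigma\subset\partial K$ with the following properties.

\noindent 1. Near each point of $\partial K\setminus\Sigma$, the set $K$ is the closure of a domain with $C^\infty$ boundary. This boundary is analytic if the data are.

\noindent 2. At each $z\in\Sigma$ the set $K$ has density zero, and in coordinates
$$w(z+y)=\tfrac12\,y\cdot A_zy+o(|y|^2),\qquad A_z\geq0,\quad A_z\neq0.$$
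The set $\{z\in\Sigma:\dim\ker A_z=k\}$ is covered by countably many $k$-dimensional Lipschitz graphs.
\end{thm}

In particular, if $M$ is closed, $f$ and $g$ are smooth and positive, and $0$ is a regular value of $f-g$, these conclusions hold on all of $\partial K$ and $\partial K^*$ for every $m$. In low dimensions the singular set can be removed by perturbation. Let $\mathcal P_m$ be the set of pairs of smooth positive functions with $\|f\wedge g\|_{L^1}<m<\min\{\|f\|_{L^1},\|g\|_{L^1}\}$, with the $C^\infty$ topology.

\begin{thm}\label{gen} (Generic regularity)
Let $M$ be closed and connected, $c\in\mathcal C$, and $m>0$. If $n\leq3$, then $\partial K$ and $\partial K^*$ are smooth closed hypersurfaces for all $(f,g)$ in an open and dense subset of $\mathcal P_m$. If $n\geq4$, then for all $(f,g)$ in a residual subset of $\mathcal P_m$ they are smooth outside a closed set of zero $\Hd^{n-3}$ measure.
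\end{thm}

The main point in the proof of Theorem \ref{map} is that contact with the obstacle does the work of the MTW condition. The obstacle bounds the potential on one side, and a mass balance argument gives a quadratic bound on the other. We may therefore blow up isotropically at points of $K$, and under isotropic rescaling every cost in $\mathcal C$ becomes quadratic. Caffarelli's theory \cite{C2,C3} applies to the limit, and the $\eps$-regularity theorems of \cite{DF,Sa} carry its conclusions back.

For Theorems \ref{fb} and \ref{gen} we study the free boundary of the source through the potential $w$ of the target, because the operator in its obstacle problem is convex, while the one for $u$ is concave. At regular points we then follow Caffarelli \cite{C1,C4}; see \cite{Le,FS,IM} for fully nonlinear versions. Uniqueness of blow-ups at singular points was proved by Savin and Yu \cite{SY} for convex operators depending only on the Hessian. Ours also depends on position and gradient, and we give a direct proof by following an averaged Hessian across scales, in the spirit of \cite{ASW}.

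Theorem \ref{gen} is an analogue of Schaeffer's conjecture for the classical obstacle problem. That conjecture was proved by Monneau \cite{Mo} for $n=2$ and by Figalli, Ros-Oton, and Serra \cite{FRS} for $n\leq4$; a recent preprint \cite{Six} treats $n=6$. We use their scheme of monotone families and cleaning estimates, with a maximum principle in place of the monotonicity formulas for the Laplacian. We do not prove generic smoothness for $n\geq4$, and we make no claim at points where $g$ vanishes.

In \S2 we collect preliminary facts and prove the quadratic bound. Theorems \ref{map} and \ref{fb} are proved in \S3, and Theorem \ref{gen} in \S4.

\section{Preliminaries}

\begin{dfn}\label{class}
The class $\mathcal C$ consists of the locally semiconcave functions $c:M\times M\to[0,\infty)$ such that:

\noindent 1. $c(x,y)=0$ if and only if $x=y$;

\noindent 2. $c$ is smooth near the diagonal, and the Hessian of $c(\cdot,y)$ at $y$ is positive definite;

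\noindent 3. if $x\neq y$, then $x$ is not a critical point of $c(\cdot,y)$, and $y$ is not a critical point of $c(x,\cdot)$.

\noindent Here a critical point is a point of differentiability with zero differential.
\end{dfn}

\begin{rem}
On a complete manifold $d^2/2$ is locally semiconcave, and $d^2(\cdot,y)/2$ has a supergradient of length $d(x,y)$ at $x$. Hence $d^2/2\in\mathcal C$. The smooth, twisted, non-degenerate costs considered in \cite{CI} also belong to $\mathcal C$, whether or not they satisfy (A3).
\end{rem}

We recall the duality of \cite[\S2]{CM}. Fix a compact set $X$ containing the supports of $f$ and $g$, with $X=M$ if $M$ is closed. Given $\lambda\geq0$, call a pair $u,w\in C(X)$ admissible if $u\geq0$, $w\leq\lambda$, and $w(y)-u(x)\leq c(x,y)$. For every partial plan $\gamma$, of any mass,
\begin{equation}\label{dual}
\int(c-\lambda)\,d\gamma\ \geq\ J(u,w):=\int (w-\lambda)g-\int uf.
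\end{equation}
The minimum of the left side and the maximum of the right side are attained and are equal. The minimal cost is a convex Lipschitz function of the mass, so for each $m$ there is a $\lambda$ for which the optimal plans of mass $m$ minimize the left side. Such a plan is supported in $\{c\leq\lambda\}$, so $m>\|f\wedge g\|_{L^1}$ forces $\lambda>0$.

In a maximizing pair, replace $w$ by the largest admissible function, and then $u$ by the smallest. We obtain a maximizing pair with
\begin{equation}\label{conj}
w(y)=\min_{x\in X}\,[u(x)+c(x,y)],\qquad u(x)=\max_{y\in X}\,[w(y)-c(x,y)],
\end{equation}
and $0\leq w\leq u\leq\lambda$. By potentials we mean any such pair. In the interior of $X$, the function $u$ is locally semiconvex and $w$ is locally semiconcave. We call $x$ and $y$ partners if $(x,y)$ belongs to the compact set
$$\Gamma:=\{(x,y)\in X\times X: w(y)=u(x)+c(x,y)\}.$$
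Every $x$ and every $y$ has a partner. Equality in (\ref{dual}) means that $\gamma$ is supported in $\Gamma$ and that
\begin{equation}\label{slack}
f_m=f\ \text{ a.e. on }\{u>0\},\qquad g_m=g\ \text{ a.e. on }\{w<\lambda\}.
\end{equation}
If $w(y)=0$ and $(x,y)\in\Gamma$, then $x=y$ and $u(y)=0$. Thus $\{u=0\}=\{w=0\}=K$, and the restriction of $\gamma$ to $X\times K$ is $(Id\times Id)_\#(g\chi_K)$. In particular,
\begin{equation}\label{bounds}
g\leq f_m\leq f\quad\text{a.e. on }K.
\end{equation}

The next lemma is the key estimate. It requires only bounds on the densities near one point.

\begin{lem}\label{growth}
Let $c\in\mathcal C$ and $x_0\in K$, and assume that $f\leq\Lambda$ and $g\geq1/\Lambda$ near $x_0$. Then there are a neighborhood $V$ of $x_0$ and a constant $C$ such that $u\leq C\dist(\cdot,K)^2$ in $V$, and
\begin{equation}\label{disp}
d(x,y)\leq C\min\{\dist(x,K),\dist(y,K)\}
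\end{equation}
whenever $(x,y)\in\Gamma$ and one of the two points lies in $V$.
\end{lem}

\begin{proof}
Choose coordinates in which $c(x,y)=(\frac12+o(1))|x-y|^2$ as $x,y\to x_0$, and let $\theta\in(0,\frac12)$ be a small constant to be fixed. If $z\in K$ and $(x,y)\in\Gamma$, then
$$u(x)+c(x,y)=w(y)\leq c(z,y).$$
Hence, if $y$ and $z$ are close enough to $x_0$, then so is $x$, and
\begin{equation}\label{easy}
|x-y|^2\leq(1+\theta^2)|y-z|^2,\qquad u(x)\leq|y-z|^2.
\end{equation}

Take $z\in K$ near $x_0$ as the origin. Let $|x_1|=r>0$ be small, set $R:=r/\theta^2$, and suppose that $u(x_1)>(2+16C_0)R^2$, where $C_0$ is a semiconvexity constant:
$$u(x)\geq u(x_1)+p\cdot(x-x_1)-C_0|x-x_1|^2\quad\text{for some }p.$$
Every $x\in \overline B_{3R}$ with $u(x)\leq2R^2$ then satisfies $p\cdot(x-x_1)<0$. Taking $x=0$ shows that $p\neq0$, and with $e:=p/|p|$ all such points satisfy $x\cdot e<\theta^2R$. Consider the cylinder
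$$Z:=\{te+y':\ R/2\leq t\leq R,\ y'\perp e,\ |y'|\leq\theta R\}.$$
If $y\in Z$ and $(x,y)\in\Gamma$, then (\ref{easy}) gives $|x|\leq3R$ and $u(x)\leq2R^2$. So $x\cdot e<\theta^2R$, and by (\ref{easy}) again,
$$|x|^2\leq2x\cdot y+\theta^2|y|^2\leq2\theta R|x|+4\theta^2R^2.$$
Thus $|x|<4\theta R$. Since $w<\lambda$ on $Z$, (\ref{slack}) yields $\int_Zg\leq\int_{B_{4\theta R}}f$, that is, $\theta^{n-1}\leq C\Lambda^2\theta^n$. This is false for small $\theta$, and the bound on $u$ follows.

Now let $x$ be near $x_0$, let $(x,y)\in\Gamma$, and let $q$ be any supergradient of $c(\cdot,y)$ at $x$. By (\ref{conj}), $-q$ is a subgradient of $u$ at $x$. Semiconvexity and $0\leq u\leq C\dist(\cdot,K)^2$ give $|q|\leq C\dist(x,K)$. For $x=x_0$ this says that $x_0$ is a critical point of $c(\cdot,y)$, so $y=x_0$. As $\Gamma$ is compact, $y$ is close to $x_0$ whenever $x$ is. There $|q|=|c_x(x,y)|\geq\frac12|x-y|$, which together with (\ref{easy}) proves (\ref{disp}).
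\end{proof}

Besides standard elliptic theory, we use the following three results. The first is stated under stronger hypotheses than in its source.

\begin{thm}\label{DFthm} (De Philippis-Figalli \cite[Theorems 4.3 and 5.3]{DF})
There is $\delta=\delta(n)>0$ with the following property. Let $E_1,E_2$ be closed sets with $B_{1/3}\subset E_i\subset B_3$, and let $b,\rho_1,\rho_2$ be smooth. Let $W$ be a supremum of functions $b(x,\cdot)+\text{const}$, whose $b$-subdifferential maps $E_1$ into $B_3$ and pushes $\rho_1\chi_{E_1}$ to $\rho_2\chi_{E_2}$. If
$$\|b-x\cdot y\|_{C^3(B_3\times B_3)}+\sum_i\|\rho_i-1\|_{C^1(B_3)}+\|W-\tfrac12|y|^2\|_{C^0(B_3)}\leq\delta,$$
then $W$ is smooth in $B_{1/9}$.
\end{thm}

\begin{thm}\label{Sathm} (Savin \cite[Theorem 1.1]{Sa})
Let $F_k(Q,p,y)$ be non-decreasing in the matrix $Q$, with $F_k(0,0,y)=0$. Assume that for $(Q,p)$ in a fixed neighborhood of $(0,0)$ and $y\in B_1$, the $F_k$ are uniformly elliptic and bounded in $C^2$, uniformly in $k$. If $F_k(D^2h_k,\nabla h_k,y)=0$ in $B_1$ and $h_k\to0$ uniformly, then $h_k\to0$ in $C^2(B_{1/2})$.
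\end{thm}

\begin{thm}\label{KNthm} (Kinderlehrer-Nirenberg \cite[Theorem $1'$]{KN})
Let $w$ solve a smooth elliptic equation $G(D^2w,\nabla w,y)=0$ on one side of a $C^1$ hypersurface, and be $C^2$ up to it. If $w=|\nabla w|=0$ and $G(0,0,y)\neq0$ on the hypersurface, then the hypersurface is smooth. It is analytic if $G$ is.
\end{thm}

We end with two measure-theoretic facts. The first is the usual cone criterion for rectifiability, and the second is a form of Sard's theorem (compare \cite{Ba}).

\begin{lem}\label{cone}
Let $E\subset\R^n$. Suppose that for each $z\in E$ there are a $k$-dimensional subspace $\Pi_z$ and a set $K_z$ with $\dist(y-z,\Pi_z)=o(|y-z|)$ as $y\to z$ in $K_z$. Suppose also that $z'\in K_z$ or $z\in K_{z'}$ for all $z,z'\in E$. Then $E$ is covered by countably many $k$-dimensional Lipschitz graphs.
\end{lem}

\begin{proof}
Choose $r_z>0$ with $\dist(y-z,\Pi_z)\leq\frac14|y-z|$ for $y\in K_z\cap B_{r_z}(z)$. Split $E$ into countably many pieces such that, on each piece, $r_z$ exceeds the diameter and the projection onto $\Pi_z$ is within $\frac14$ of the projection onto a fixed subspace $\Pi$. Two points of one piece satisfy $\dist(z'-z,\Pi)\leq\frac12|z'-z|$, so the piece lies on a Lipschitz graph over $\Pi$.
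\end{proof}

\begin{lem}\label{sard}
Let $E\subset\R^{n-1}$ be bounded, and let $\tau:E\to\R$ satisfy $|\tau(x)-\tau(y)|\leq C|x-y|^2$. Then for a.e. $s$, the set $\tau^{-1}(s)$ is empty if $n\leq3$ and is $\Hd^{n-3}$-null if $n\geq4$.
\end{lem}

\begin{proof}
We may assume that $E$ is compact and, since $\R\subset\R^2$, that $n\geq3$. Let $x$ be a density point of $E$ and $N\in\mathbb N$. For small $r$, each point of $E\cap B_r(x)$ is joined to $x$ by $N$ steps in $E$ of length at most $3r/N$. So the oscillation of $\tau$ on $E\cap B_r(x)$ is at most $Cr^2/N$.

Given $\eps>0$, we can therefore cover the density points by balls with $\sum r_i^{n-1}\leq C$ on which $\tau$ oscillates by at most $\eps r_i^2$. We cover the remaining null set by balls with $\sum r_i^{n-1}\leq\eps$. Let $I_i$ be the smallest interval containing the values of $\tau$ on the $i$-th ball. The function $\sum r_i^{n-3}\chi_{I_i}(s)$, summed over both families, has integral at most $C\eps$ and controls the Hausdorff content $\Hd_\infty^{n-3}(\tau^{-1}(s))$.
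\end{proof}

\section{Regularity theory}

We work near $x_0\in K$ in the coordinates of Lemma \ref{growth}, and take densities with respect to Lebesgue measure. For $(y,p)$ near $(x_0,0)$, let $\Phi(y,p)$ be the solution $x$ near $x_0$ of $c_y(x,y)=p$, and set
$$\Theta(y,p):=c_{yy}(\Phi,y),\qquad \omega(y,p):=|\det c_{xy}(\Phi,y)|\,\frac{g(y)}{f(\Phi)}.$$
If $w$ is differentiable at $y$, the only partner of $y$ is $S(y):=\Phi(y,\nabla w(y))$. Likewise, a.e. $x$ near $x_0$ has only one partner. By (\ref{disp}), partners of points outside $K$ lie outside $K$. So on any open set near $x_0$ which is disjoint from $K$ and on which $w$ is smooth, (\ref{slack}) and the area formula give $f(S)|\det DS|=g$. Differentiating $\nabla w=c_y(S,y)$ and using (\ref{conj}), we obtain there
\begin{equation}\label{MA}
\begin{gathered}
\Theta(y,\nabla w)-D^2w=-c_{yx}(S,y)\,DS\geq0,\\
\det\big(\Theta(y,\nabla w)-D^2w\big)=\omega(y,\nabla w).
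\end{gathered}
\end{equation}

\begin{proof}[\bf{Proof of Theorem \ref{map}}]
We claim that for some neighborhood $V$ of $x_0$, the function $w$ is smooth in $V\setminus K$ and
\begin{equation}\label{ell}
C^{-1}I\leq\Theta(y,\nabla w)-D^2w\leq CI\quad\text{in }V\setminus K.
\end{equation}
Otherwise there are points $y_k\notin K$ tending to $x_0$ such that either $w$ is not smooth near $y_k$, or (\ref{ell}) fails at $y_k$ with $C=k$. We pass to subsequences freely.

\emph{Step 1: blow-up.} Let $z_k\in K$ be nearest to $y_k$, put $r_k:=|y_k-z_k|$, and define
$$u_k(x):=\frac{u(z_k+r_kx)}{r_k^2},\qquad w_k(y):=\frac{w(z_k+r_ky)}{r_k^2}.$$
The rescaled costs $c_k(x,y):=r_k^{-2}c(z_k+r_kx,z_k+r_ky)$ converge to $\frac12|x-y|^2$ in $C^\infty_{loc}$. The $u_k$ are uniformly semiconvex, the $w_k$ are uniformly semiconcave, and $0\leq w_k\leq u_k\leq C|\cdot|^2$ by Lemma \ref{growth}. Hence they converge locally uniformly to functions $u_\infty,w_\infty$.

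By (\ref{disp}), rescaled partners satisfy $C^{-1}|x|\leq|y|\leq C|x|$. So (\ref{conj}) passes to the limit, and
$$U:=\tfrac12|x|^2+u_\infty,\qquad W:=\tfrac12|y|^2-w_\infty$$
are Legendre transforms of each other. Limits of pairs of rescaled partners lie on the graph of $\partial U$. For the same reason the rescaled plans converge to a measure on this graph whose marginals are the limits of their marginals. By (\ref{slack}) and (\ref{bounds}), these are $\rho\,dx$ and $g(x_0)\,dy$, where $(f\wedge g)(x_0)\leq\rho\leq f(x_0)$. Since $W$ is differentiable a.e., we get $g(x_0)|\partial U(E)|=\int_E\rho$ for compact sets $E$. Thus
$$\det D^2U=\rho/g(x_0)\quad\text{in }\R^n,\text{ in the sense of Alexandrov.}$$

\emph{Step 2: regularity of the limit.} By Caffarelli's localization theorem \cite{C2}, the set where $U$ agrees with a supporting plane is either a point or has no extreme points. It is compact because $U\geq\frac12|x|^2$. So $U$ is strictly convex.

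Let $x_k$ be a partner of $y_k$, and let $(\bar x,\bar y)$ be the limit of the rescaled pairs. By (\ref{disp}), $\dist(x_k,K)\geq r_k/C$. Hence a fixed ball about $\bar x$ avoids the rescaled contact sets, the rescaled $f_m$ converge smoothly there, and $\rho=f(x_0)$ there. By interior regularity for strictly convex solutions \cite{C3}, $U$ is smooth near $\bar x$ with $D^2U>0$. Consequently $W$ is smooth near $\bar y=\nabla U(\bar x)$, with $D^2W>0$ and $\det D^2W=g(x_0)/f(x_0)$.

\emph{Step 3: regularity of $w_k$.} Put $W_k:=\frac12|y|^2-w_k$ and $b_k:=\frac12|x|^2+\frac12|y|^2-c_k$, so that $W_k\to W$ and $b_k\to x\cdot y$. With $P:=D^2W(\bar y)^{-1/2}$, substitute $\bar x+\ell P^{-1}x$ for $x$ and $\bar y+\ell Py$ for $y$, remove the affine terms, and divide by $\ell^2$. The two limiting densities become equal, and we normalize them to be $1$. For a small fixed $\ell$, the function $W$ becomes as close as we wish to $\frac12|y|^2$ in $C^2(B_4)$.

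Let $E_1:=\overline B_1$, and let $E_2$ be the set of partners of points $y\in E_1$ in the $k$-th problem. Pairs of partners accumulate only on the graph of $\nabla W$, so $B_{1/3}\subset E_2\subset B_3$ for large $k$. As a.e. $x$ has only one partner, the plan couples the restrictions of the two densities to $E_1$ and $E_2$. Theorem \ref{DFthm} shows that, for large $k$, $w_k$ is smooth near a fixed closed ball $\overline B$ centered at $\bar y$.

Thus $w_k$ solves the rescaled equation (\ref{MA}) in $B$. The coefficients of this equation converge smoothly to those of $\det(I-D^2w_\infty)=g(x_0)/f(x_0)$. The linearization of the latter at $w_\infty$ is invertible with Dirichlet data on $B$. So the implicit function theorem gives solutions $\tilde w_k$ of the $k$-th equation with $\tilde w_k\to w_\infty$ in $C^{2,\alpha}(\overline B)$, and hence in $C^\infty_{loc}(B)$. Apply Theorem \ref{Sathm} to $w_k-\tilde w_k$ in a smaller ball, extending the determinant by zero outside the non-negative matrices. It gives $w_k\to w_\infty$ in $C^2$ near $\bar y$. So the matrices in (\ref{ell}) at $y_k$ converge to $D^2W(\bar y)>0$. This contradiction proves the claim.

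\emph{Step 4: conclusion.} By (\ref{MA}) and (\ref{ell}), $S$ is a local diffeomorphism off $K$, with $DS$ and $DS^{-1}$ bounded. The identity $u(S(y))=w(y)-c(S(y),y)$ shows that $u$ is smooth off $K$ near $x_0$. So each $x$ near $x_0$ has a single partner $T(x)$, and $T=S^{-1}$. By (\ref{disp}), both maps are continuous and equal to the identity on $K$. Therefore both are Lipschitz, and so are $\nabla w=c_y(S,y)$ and $\nabla u=-c_x(x,T)$. Finally, $f_m=g$ on $K\cap V$ because $S=T=Id$ there.
\end{proof}

\begin{rem}\label{unif} (Uniformity)
The compactness arguments above allow the data to vary along the sequence. In the last paragraph of the proof of Lemma \ref{growth}, one first passes to a uniform limit of the potentials, which are equi-Lipschitz; the quadratic bound on $u$ survives in the limit. Hence if $M$ is closed, $\lambda$ is bounded below, and $(f,g)$ ranges in a compact set of smooth positive pairs, then (\ref{ell}) and the $C^{1,1}$ bound hold in $B_{r_0}(z)$ for every $z\in K$, with uniform $r_0$ and $C$.
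\end{rem}

We now write (\ref{MA}) as an obstacle problem. Set $\Omega:=\{w>0\}$,
$$G(Q,p,y):=-\log\det\big(\Theta(y,p)-Q\big)+\log\omega(y,p),$$
and $G[w]:=G(D^2w,\nabla w,y)$. Since $c_{yy}=-c_{yx}$ on the diagonal,
\begin{equation}\label{obs}
G[w]=0\ \text{ in }\Omega,\qquad G(0,0,y)=\log\frac{g(y)}{f(y)}.
\end{equation}
We restrict $Q$ to a set $\{C^{-1}I\leq I-Q\leq CI\}$ containing $0$ and the values of $D^2w$, and $(p,y)$ to a small ball about $(0,x_0)$. There $G$ is smooth, uniformly elliptic, and uniformly convex in $Q$. Hence, for large $C$,
\begin{equation}\label{cvx}
G(Q,p,y)+C(|p|^2+|y|^2)\quad\text{is jointly convex.}
\end{equation}

\begin{lem}\label{sign}
Either $f(x_0)>g(x_0)$, or $f-g$ and $\nabla(f-g)$ vanish at $x_0$.
\end{lem}

\begin{proof}
By (\ref{bounds}), $K\cap\{f<g\}$ is a null set. So $G[w]-G(0,0,y)<0$ a.e. in $\{f<g\}$ near $x_0$. The left side is a linear uniformly elliptic operator with bounded coefficients applied to $w$. By the strong maximum principle, $w>0$ in $\{f<g\}$, so $f(x_0)\geq g(x_0)$. If equality holds and $\nabla(f-g)(x_0)\neq0$, Hopf's lemma in $\{f<g\}$ contradicts $\nabla w(x_0)=0$.
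\end{proof}

For the rest of this section we assume $f(x_0)>g(x_0)$ and stay in a small neighborhood of $x_0$. Let $L:=G_Q[w]:D^2+G_p[w]\cdot\nabla$ be the linearized operator in $\Omega$. By (\ref{cvx}), $G(0,0,y)\geq-Lw-C|\nabla w|^2$. Using this and differentiating (\ref{obs}), we find $\theta_0>0$ such that
\begin{equation}\label{lin}
Lw\geq\theta_0,\qquad L(\xi\cdot\nabla w)=-\xi\cdot G_y[w]=O(|\xi|)\qquad\text{in }\Omega.
\end{equation}

\begin{lem}\label{comp}
There is $\theta_1>0$ with the following property. Let $h$ be continuous in $\overline B_{2r}(z)$, locally $C^{1,1}$ in $\Omega$, and non-negative on $\partial K$. If $Lh\leq-\delta<0$ and $h\geq-\theta_1\delta r^2$ in $\Omega\cap B_{2r}(z)$, then $h\geq0$ in $\Omega\cap B_r(z)$.
\end{lem}

\begin{proof}
Let $y_0\in\Omega\cap B_r(z)$. For small $\theta_1$, the function $h+\theta_1\delta|y-y_0|^2$ is a supersolution in $\Omega\cap B_r(y_0)$ and is non-negative on the boundary. So $h(y_0)\geq0$.
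\end{proof}

Taking $h=-w$ gives the non-degeneracy estimate
\begin{equation}\label{nondeg}
\sup_{B_{2r}(z)}w\geq\theta_0\theta_1r^2\qquad\text{for }z\in\partial K.
\end{equation}

A blow-up at $z\in\partial K$ is a $C^1_{loc}$ limit $v$ of functions $r_k^{-2}w(z_k+r_k\,\cdot)$, where $r_k\to0$ and $\partial K\ni z_k\to z$. It is centered if $z_k=z$. We may assume that the rescaled contact sets converge to a closed set $K_\infty$, on which $v=|\nabla v|=0$. Off $K_\infty$ the convergence is smooth, by the Evans-Krylov and Schauder estimates, and $G(D^2v,0,z)=0$.

\begin{lem}\label{convex}
Every blow-up is convex.
\end{lem}

\begin{proof}
Let $-\mu$ be the lower limit of the least eigenvalue of $D^2w(y)$ as $y\to z$ in $\Omega$. It suffices to show $\mu\leq0$. Suppose $\mu>0$, and take points $y_k$ which realize the limit. Rescale about their nearest points in $K$, with $r_k=\dist(y_k,K)$. We get a blow-up $v$ and a unit vector $e$ such that $v_{ee}\geq-\mu$ off $K_\infty$, with equality at some $\bar y\notin K_\infty$.

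As $G$ is convex in $Q$, $v_{ee}$ is a supersolution of the linearized equation. So $v_{ee}\equiv-\mu$ in the component of $\R^n\setminus K_\infty$ containing $\bar y$. Choose the sign of $e$ so that $v_e(\bar y)\leq0$. Then $v_e(\bar y+te)\leq-\mu t$ until this ray meets $K_\infty$. Since $\nabla v=0$ on $K_\infty$, it never does. This contradicts $v\geq0$.
\end{proof}

We call $z\in\partial K$ regular if some centered blow-up at $z$ vanishes on an open set, and singular otherwise. Let $\Sigma$ be the set of singular points.

\begin{lem}\label{regular}
Near a regular point, $K$ is the closure of a domain with smooth boundary.
\end{lem}

\begin{proof}
Let $v$ be a centered blow-up at $z$, along radii $r_k$. Suppose that for a bounded set of vectors $\xi$,
\begin{equation}\label{dir}
\xi\cdot\nabla v-v\geq0\quad\text{in }B_\rho.
\end{equation}
By (\ref{lin}), $h:=r_k\,\xi\cdot\nabla w-w$ satisfies $Lh\leq-\theta_0/2$ and $h\geq-o(r_k^2)$ in $\Omega\cap B_{\rho r_k}(z)$. Lemma \ref{comp} then gives $\xi\cdot\nabla w\geq0$ in a neighborhood of $z$, for all these $\xi$.

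If $v$ vanishes on $B_{2\rho}(-\xi_0)$, then $0=v(y-\xi)\geq v(y)-\xi\cdot\nabla v(y)$ for $y\in B_\rho$ and $\xi\in B_\rho(\xi_0)$. This is (\ref{dir}). So near a regular point $w$ is non-decreasing in an open cone of directions, say with axis $e_n$, and $\partial K$ is a Lipschitz graph.

Let $v$ now be any blow-up at a point $z'$ of this graph. It is monotone in the same cone, so by (\ref{nondeg}) the set $\{v>0\}$ is a Lipschitz epigraph with $0$ on its boundary. The derivatives $v_i$ solve one linear uniformly elliptic equation there, vanish on the boundary, and satisfy $|v_i|\leq Cv_n$ and $v_n>0$. By the boundary Harnack inequality \cite[Theorem 1.1]{DS}, applied at arbitrarily large scales, the ratio of two positive solutions vanishing on the boundary is bounded below by a positive constant. Hence $v_i-(\inf v_i/v_n)v_n\equiv0$. So $\nabla v$ has a constant direction, and
$$v=\tfrac\alpha2(y\cdot\nu)_+^2,\qquad |\nu|=1,\quad G(\alpha\,\nu\otimes\nu,0,z')=0.$$

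This function satisfies (\ref{dir}) for all unit vectors with $\xi\cdot\nu\geq\rho$. Apply the first paragraph to a centered blow-up at $z'$, with $\rho$ arbitrarily small. It follows that $\partial K$ is $C^1$ and that all blow-ups at $z'$ have the same $\nu$, namely the normal at $z'$. If $\Omega\ni y_k\to z'$, rescaling about the nearest points of $K$ shows that $D^2w(y_k)\to\alpha\,\nu\otimes\nu$. Thus $w$ is $C^2$ up to $\partial K$, and Theorem \ref{KNthm} applies.
\end{proof}

\begin{lem}\label{singular}
At a singular point $z$ the centered blow-up is unique. It has the form $\frac12y\cdot A_zy$ with $A_z\geq0$ and $A_z\neq0$.
\end{lem}

\begin{proof}
Take $z=0$ and $c_{yy}(0,0)=I$. Put $G_0(Q):=-\log\det(I-Q)$, $\kappa:=\log(f/g)(0)>0$, and $w_r:=r^{-2}w(r\,\cdot)$. By (\ref{obs}),
\begin{equation}\label{frozen}
G_0(D^2w_r)=\kappa-\kappa\chi_{\{w_r=0\}}+O(r)\quad\text{a.e. in }B_1.
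\end{equation}
The zero set of a centered blow-up $v$ is convex with empty interior, hence null. So $v\in C^{1,1}$ solves $G_0(D^2v)=\kappa$ in $\R^n$. The Evans-Krylov estimate on large balls gives $v=\frac12y\cdot Ay$, with $A\geq0$ and $G_0(A)=\kappa$. Let $\mathcal A$ be the compact set of matrices which arise in this way, and let $A_0\in\mathcal A$ have the least Frobenius norm. We show that $\mathcal A=\{A_0\}$.

\emph{Step 1: an averaged Hessian.} Rotate so that $A_0=\operatorname{diag}(\alpha_i)$, where $0\leq\alpha_i<1$, and write $a(Q):=DG_0(Q)=(I-Q)^{-1}$. Let $\eta\in C_c^\infty(B_1)$ be a non-negative function of $\sum(1-\alpha_i)y_i^2$ with $\eta(0)>0$ and $\int\eta=1$. Then $y\eta=-a(A_0)\nabla\zeta$ for some $\zeta\in C_c^\infty(B_1)$. Define
$$H(r):=\int\eta\,D^2w_r,\qquad e(r):=\int_{B_1}|D^2w_r-H(r)|^2,\qquad \eps(r):=\min_P\int_{B_1}|w_r-P|,$$
where $P$ runs over polynomials of degree at most two. The set of limit points of $H(r)$ as $r\to0$ is $\mathcal A$. Moreover $e(r)$, $\eps(r)$, and $\sup_{B_1}|w_r-\frac12y\cdot H(r)y|$ tend to zero.

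Write $H=H(r)$ and set
$$\mu_r:=G_0(D^2w_r)-G_0(H)-a(H):(D^2w_r-H)+\kappa\chi_{\{w_r=0\}}.$$
For small $r$, $\mu_r$ is comparable to $|D^2w_r-H|^2$ a.e. Indeed, $G_0$ is uniformly convex, $|H|$ is bounded below, and $D^2w_r=0$ a.e. on $\{w_r=0\}$. By (\ref{frozen}),
\begin{equation}\label{poisson}
a(H):(D^2w_r-H)=\kappa-G_0(H)-\mu_r+O(r).
\end{equation}
Integrating against $\eta$ gives $\kappa-G_0(H)=O(e+r)$.

Subtract from $w_r$ the Newtonian potential, for the operator $a(H):D^2$, of the right side of (\ref{poisson}) on $B_1$. This potential is $O(e+r)$ in $L^1(B_1)$. The operator takes a constant value on what remains, so the third derivatives of the remainder are $O(\eps+e+r)$ in $B_{1/2}$. Taylor's formula gives, for a small fixed $\rho$,
\begin{equation}\label{decay}
\eps(\rho r)\leq\tfrac12\eps(r)+C\big(e(r)+r\big).
\end{equation}
We also take $\rho$ so small that $\eta>0$ on $\overline B_\rho$.

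\emph{Step 2: the evolution of $H$.} Let $0<\delta\ll\sigma^2\ll1$; the constants $C$ below do not depend on $\delta$ or $\sigma$. Consider small radii with $|H(r)-A_0|\leq\delta$. Integrating by parts,
$$rH'(r)=-\int\operatorname{div}(y\eta)\,D^2w_r=\int\big(a(A_0):D^2w_r\big)D^2\zeta.$$
Replacing $a(A_0)$ by $a(H)$ changes the last integral by $O(\delta\eps)$. To see this, subtract the optimal $P$ from $w_r$, which is harmless since $\int D^2\zeta=0$, and move all derivatives onto $\zeta$. By (\ref{poisson}),
\begin{equation}\label{evol}
rH'(r)=-\int\mu_r\,D^2\zeta+O(\delta\eps+r),\qquad\text{so}\quad |rH'(r)|\leq C(e+\eps+r).
\end{equation}

We contract this with $A_0$. Since $A_0\neq0$,
$$-A_0:D^2\zeta=\sum_i\alpha_i(1-\alpha_i)(\eta+y_i\,\partial_i\eta)\geq C^{-1}\eta-C\dist(y,\ker A_0).$$
In the part of $B_1$ where $\dist(y,\ker A_0)>\sigma/2$ we have $w_r>0$, with uniform interior estimates of all orders. Also $|D^2P-H|\leq C\eps$, so $\kappa-G_0(D^2P)=O(e+\eps+r)$. Hence in this region $w_r-P$ solves a linear elliptic equation with smooth coefficients, whose right side is locally $O(e+\eps+r)$ in $C^1$. Schauder estimates give
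$$\mu_r\leq C_\sigma(e+\eps+r)^2\quad\text{on }\operatorname{spt}\zeta\cap\{\dist(y,\ker A_0)>\sigma\}.$$
Finally, $\int\mu_r\eta\geq C^{-1}e(\rho r)$. Altogether, for $r$ small depending on $\sigma$,
\begin{equation}\label{lyap}
rA_0:H'(r)\geq C^{-1}e(\rho r)-C\sigma\big(e(r)+\eps(r)\big)-Cr.
\end{equation}

\emph{Step 3: conclusion.} Suppose $\mathcal A\neq\{A_0\}$. For every small $\delta$ there is then a sequence of intervals $[r_1,r_2]$ with $r_2\to0$, on which $|H-A_0|\leq\delta$, and such that
$$H(r_2)\to A_0,\qquad H(r_1)\to A_1\in\mathcal A,\qquad |A_1-A_0|=\delta.$$
Let $\mathcal E:=\int_{r_1}^{r_2}e(r)\frac{dr}r$. Since $e$ and $\eps$ tend to zero, replacing $r$ by $\rho r$ in their arguments changes their integrals by $o(1)$. So (\ref{decay}) gives $\int_{r_1}^{r_2}\eps\frac{dr}r\leq C\mathcal E+o(1)$. Fix $\sigma$ small and integrate (\ref{evol}) and (\ref{lyap}):
$$\delta\leq C\mathcal E+o(1),\qquad A_0:(A_0-A_1)\geq C^{-1}\mathcal E-o(1).$$
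Thus $A_0:(A_0-A_1)\geq\delta/C$, and $|A_1|^2\leq|A_0|^2-2\delta/C+\delta^2$. For small $\delta$ this contradicts the choice of $A_0$.
\end{proof}

\begin{proof}[\bf{Proof of Theorem \ref{fb}}]
The first assertion is Lemma \ref{sign}. Lemma \ref{regular} and Theorem \ref{KNthm} give part 1 and show that $\Sigma$ is relatively closed. Lemma \ref{singular} gives the expansion in part 2. It implies that $\dist(y-z,\ker A_z)=o(|y-z|)$ as $y\to z$ in $K$. So $K$ has density zero at $z$, and Lemma \ref{cone} with $K_z=K$ gives the covering.

It remains to bound the measure. By (\ref{MA}), the matrix $a:=G_Q[w]$ equals $-(DS)^{-1}c_{yx}(S,y)^{-1}$. The cofactor matrix of $DS$ is divergence free, and $\det DS=g/f(S)$ is Lipschitz. So $\operatorname{div}a$ is bounded in $\Omega$, and by (\ref{lin}) so is $\operatorname{div}(a\nabla\partial_iw)$. Test this against a cutoff function times
$$\operatorname{sign}(\partial_iw)\min\{(|\partial_iw|-t)_+,r\},$$
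which vanishes near $K$. Letting $t\to0$ and summing over $i$, we get locally
$$\int_{\Omega\cap\{|\nabla w|<r\}}|D^2w|^2\leq Cr.$$
By (\ref{lin}), $|D^2w|\geq C^{-1}$ in $\Omega$ near $x_0$. Hence $|\Omega\cap\{|\nabla w|<r\}|\leq Cr$ there. By (\ref{nondeg}) and the $C^{1,1}$ bound, each ball $B_r(z)$ with $z\in\partial K$ contains a ball of radius $r/C$ which lies in $\Omega\cap\{|\nabla w|<Cr\}$. So at most $Cr^{1-n}$ of the balls $B_r(z)$ can be disjoint, and $\Hd^{n-1}(\partial K)$ is locally finite.
\end{proof}

\section{Generic regularity on closed Riemannian manifolds}

In this section $M$ is closed and connected, and all densities are smooth and positive. We perturb $f$ to $e^sf$ while keeping $\lambda$ fixed. The potentials may be singular away from the contact sets, and we have no quantitative control on their dependence on $s$. The argument uses only that this dependence is monotone.

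\begin{lem}\label{family}
Let $(f,g)\in\mathcal P_m$.

\noindent 1. The triple $(\lambda,u,w)$ is unique, and it depends continuously on $(f,g)$ in the uniform norm.

\noindent 2. With this $\lambda$, let $\gamma_s$ and $(u_s,w_s)$ be a minimizer and potentials in (\ref{dual}) for the pair $(e^sf,g)$. Then the mass $m(s)$ of $\gamma_s$ tends to $m$ as $s\to0$, and $w_s\to w$ uniformly.

\noindent 3. If $s'<s$, then $w_s\leq w_{s'}$.
\end{lem}

\begin{proof}
Fix an optimal plan $\gamma$. By (\ref{slack}) and (\ref{bounds}), $f_m>0$ a.e. So for a.e. $x$ there is a $y$ with $(x,y)\in\operatorname{spt}\gamma$, and $\nabla u(x)=-c_x(x,y)$ for any choice of potentials. This determines $u$ up to a constant. Since $m$ is smaller than both total masses, $K$ and $K^*$ are non-empty. Hence $\min u=0$ and $\max u=\lambda\leq\max c$, which gives uniqueness. The potentials are equi-Lipschitz and equality in (\ref{dual}) passes to limits, which gives continuity.

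The proof of the identity $f-f_m=(f-g)\chi_K$ uses only equality in (\ref{dual}). So every minimizer in (\ref{dual}) for $(f,g,\lambda)$ has mass $\|f\|_{L^1}-\int_K(f-g)=m$. Part 2 follows by the same compactness.

For part 3, let $J_s$ be the functional in (\ref{dual}) for $(e^sf,g)$. Pointwise minima and maxima of admissible pairs are admissible. Therefore
\begin{align*}
0&\geq J_s(u_s\wedge u_{s'},w_s\wedge w_{s'})-J_s(u_s,w_s)\\
&\qquad+J_{s'}(u_s\vee u_{s'},w_s\vee w_{s'})-J_{s'}(u_{s'},w_{s'})\\
&=(e^s-e^{s'})\int(u_s-u_{s'})_+f.
\end{align*}
Thus $u_s\leq u_{s'}$, and $w_s\leq w_{s'}$ by (\ref{conj}).
\end{proof}

Assume now that $0$ is a regular value of $f-g$, so that $f>g$ on $K$ by Lemma \ref{sign}. Let $K_s$ and $\Sigma_s$ be the contact set and the singular set of $w_s$. For small $|s|$, the set $K_s$ lies in any prescribed neighborhood of $K$. By Remark \ref{unif}, the constants in (\ref{ell}), (\ref{cvx}), (\ref{lin}), and Lemma \ref{comp} are uniform in $s$. The next lemma says that the contact set recedes quickly from a singular point as $s$ decreases.

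\begin{lem}\label{clean}
Each point of $K$ has a coordinate neighborhood $V$ such that, for small $|s|$ and $|s'|$,
$$s-s'\leq C|z-z'|^2\qquad\text{whenever }z\in\Sigma_s\cap V\text{ and }z'\in K_{s'}\cap V.$$
\end{lem}

\begin{proof}
Take $V$ to be a ball of radius $r$, where $r$ is small compared with the radius in Remark \ref{unif}. Put $\xi:=z'-z$ and $\delta:=s-s'$, and suppose that $\delta>C_1|\xi|^2$ for a large constant $C_1$. Let $\Omega$ and $L$ be the positivity set and the linearized operator of $w_s$. With $G$ defined from $(f,g)$, we have $G[w_s]=s$ in $\Omega$. By (\ref{bounds}) and (\ref{obs}), $G[w_{s'}]\leq s'$ a.e. In $B_{2r}(z)$ define
$$E(y):=w_{s'}(y+\xi)-w_s(y)-\xi\cdot\nabla w_s(y).$$
Then $E\geq0$ on $\partial K_s$. Also $E\geq-C|\xi|^2$, because $w_{s'}\geq w_s$ and $w_s\in C^{1,1}$.

Compare $G[w_{s'}](y+\xi)$ with $G[w_s](y)$ by means of (\ref{cvx}), and use the second identity in (\ref{lin}). This gives, a.e. in $\Omega$,
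\begin{align*}
LE&\leq-\delta+C|\nabla w_{s'}(y+\xi)-\nabla w_s(y)|^2+C|\xi|^2\\
&\leq-\delta+C|\nabla E|^2+C|\xi|^2.
\end{align*}
Let $\tilde E:=(1-e^{-\beta E})/\beta$, so that $\tilde E\leq E$. The function $E$ is uniformly bounded. So for a large fixed $\beta$, and $C_1$ large, we have $L\tilde E\leq-\delta/C$ and $\tilde E\geq-C|\xi|^2$.

For a unit vector $e$, consider $\tilde E-t\,e\cdot\nabla w_s$. If $t>0$ is a small multiple of $\delta$ and $C_1$ is large, this function satisfies the hypotheses of Lemma \ref{comp}. Therefore $E\geq t|\nabla w_s|$ in $\Omega\cap B_r(z)$. Since $z'\in K_{s'}$, we have $w_{s'}(y+\xi)\leq C|y-z|^2$, and so
$$-\xi\cdot\nabla w_s(y)\geq t|\nabla w_s(y)|-C|y-z|^2\qquad\text{in }B_r(z).$$
Blowing up at $z$ yields $-\xi\cdot A_zy\geq t|A_zy|$ for all $y$. Adding the inequalities for $y$ and $-y$ gives $A_z=0$, a contradiction.
\end{proof}

\begin{proof}[\bf{Proof of Theorem \ref{gen}}]
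By symmetry it suffices to treat $\partial K$. Let $\mathcal R\subset\mathcal P_m$ be the set of pairs for which $0$ is a regular value of $f-g$. It is open, and it is dense by Sard's theorem.

\emph{Density.} Let $(f,g)\in\mathcal R$, let $V$ be as in Lemma \ref{clean}, and let $\mathcal S$ be the union of the sets $\Sigma_s\cap V$ for small $|s|$. By that lemma, each $z\in\mathcal S$ is singular for exactly one parameter $\tau(z)$, and
$$|\tau(z)-\tau(z')|\leq C|z-z'|^2\qquad\text{on }\mathcal S.$$
If $\tau(z')\leq\tau(z)$, then $z'\in K_{\tau(z)}$ by Lemma \ref{family}. We may thus apply Lemma \ref{cone}, attaching to $z$ the set $K_{\tau(z)}$ and a hyperplane containing $\ker A_z$. It covers $\mathcal S$ by countably many Lipschitz hypersurfaces. Apply Lemma \ref{sard} on each of them, and cover $K$ by finitely many of the sets $V$. We conclude that for a.e. small $s$, the set $\Sigma_s$ is empty if $n\leq3$ and is $\Hd^{n-3}$-null if $n\geq4$.

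The functions $(u_s,w_s)$ are also the potentials for the pair $\frac m{m(s)}(e^sf,g)$ and the mass $m$. This pair tends to $(f,g)$ as $s\to0$. So the pairs with the required property are dense.

\emph{Stability.} We claim that the compact set $\Sigma$ depends upper semicontinuously on $(f,g)\in\mathcal R$. Let $(f_j,g_j)\to(f,g)$, with potentials $w^j$ and singular points $z_j\to z$. By Lemma \ref{family} and Remark \ref{unif}, $w^j\to w$ in $C^1$ near $z$. By (\ref{nondeg}), $z\in\partial K$.

Suppose $z$ is regular, and fix one small radius $r_k$ in the first paragraph of the proof of Lemma \ref{regular}. For large $j$, the functions $r_k\,\xi\cdot\nabla w^j-w^j$ with $\xi\in B_\rho(\xi_0)$ also satisfy the hypotheses of Lemma \ref{comp}. So $w^j$ is monotone in an open cone of directions in a fixed neighborhood of $z$. Its contact set then contains a truncated cone with vertex $z_j$, and $z_j$ is regular. This contradiction proves the claim.

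It follows that the condition $\Sigma=\emptyset$ is open in $\mathcal R$, which settles the case $n\leq3$. For $n\geq4$, each of the conditions $\Hd^{n-3}_\infty(\Sigma)<1/i$, $i\in\mathbb N$, defines an open and dense set. Their intersection is the required residual set.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ASW} J. Andersson, H. Shahgholian, and G. S. Weiss, \emph{Uniform regularity close to cross singularities in an unstable free boundary problem}, Comm. Math. Phys. 296 (2010).

\bibitem{Ba} S. M. Bates, \emph{Toward a precise smoothness hypothesis in Sard's theorem}, Proc. Amer. Math. Soc. 117 (1993).

\bibitem{C1} L. A. Caffarelli, \emph{The regularity of free boundaries in higher dimensions}, Acta Math. 139 (1977).

\bibitem{C2} L. A. Caffarelli, \emph{A localization property of viscosity solutions to the Monge-Amp\`ere equation and their strict convexity}, Ann. of Math. 131 (1990).

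\bibitem{C3} L. A. Caffarelli, \emph{Interior $W^{2,p}$ estimates for solutions of the Monge-Amp\`ere equation}, Ann. of Math. 131 (1990).

\bibitem{C4} L. A. Caffarelli, \emph{The obstacle problem revisited}, J. Fourier Anal. Appl. 4 (1998).

\bibitem{CM} L. A. Caffarelli and R. J. McCann, \emph{Free boundaries in optimal transport and Monge-Amp\`ere obstacle problems}, Ann. of Math. 171 (2010).

\bibitem{CI} S. Chen and E. Indrei, \emph{On the regularity of the free boundary in the optimal partial transport problem for general cost functions}, J. Differential Equations 258 (2015); arXiv:1303.2715.

\bibitem{CLW} S. Chen, J. Liu, and X.-J. Wang, \emph{$C^{2,\alpha}$ regularity of free boundaries in optimal transportation}, arXiv:1911.10503.

\bibitem{DF} G. De Philippis and A. Figalli, \emph{Partial regularity for optimal transport maps}, Publ. Math. Inst. Hautes \'Etudes Sci. 121 (2015).

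\bibitem{DS} D. De Silva and O. Savin, \emph{A short proof of boundary Harnack inequality}, arXiv:1909.00062.

\bibitem{Fi} A. Figalli, \emph{The optimal partial transport problem}, Arch. Ration. Mech. Anal. 195 (2010).

\bibitem{FRS} A. Figalli, X. Ros-Oton, and J. Serra, \emph{Generic regularity of free boundaries for the obstacle problem}, Publ. Math. Inst. Hautes \'Etudes Sci. 132 (2020).

\bibitem{FS} A. Figalli and H. Shahgholian, \emph{A general class of free boundary problems for fully nonlinear elliptic equations}, Arch. Ration. Mech. Anal. 213 (2014).

\bibitem{In} E. Indrei, \emph{Free boundary regularity in the optimal partial transport problem}, J. Funct. Anal. 264 (2013).

\bibitem{IM} E. Indrei and A. Minne, \emph{Regularity of solutions to fully nonlinear elliptic and parabolic free boundary problems}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 33 (2016).

\bibitem{KN} D. Kinderlehrer and L. Nirenberg, \emph{Regularity in free boundary problems}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 4 (1977).

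\bibitem{Le} K.-A. Lee, \emph{The obstacle problem for Monge-Amp\`ere equation}, Comm. Partial Differential Equations 26 (2001).

\bibitem{Lo} G. Loeper, \emph{On the regularity of solutions of optimal transportation problems}, Acta Math. 202 (2009).

\bibitem{LV} G. Loeper and C. Villani, \emph{Regularity of optimal transport in curved geometry: the nonfocal case}, Duke Math. J. 151 (2010).

\bibitem{MTW} X.-N. Ma, N. S. Trudinger, and X.-J. Wang, \emph{Regularity of potential functions of the optimal transportation problem}, Arch. Ration. Mech. Anal. 177 (2005).

\bibitem{Mo} R. Monneau, \emph{On the number of singularities for the obstacle problem in two dimensions}, J. Geom. Anal. 13 (2003).

\bibitem{OA} OpenAI, \emph{Uniform bi-H\"older transport from weak MTW}, preprint (2026), github.com/openai/math.

\bibitem{Sa} O. Savin, \emph{Small perturbation solutions for elliptic equations}, Comm. Partial Differential Equations 32 (2007).

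\bibitem{SY} O. Savin and H. Yu, \emph{Regularity of the singular set in the fully nonlinear obstacle problem}, J. Eur. Math. Soc. 25 (2023).

\bibitem{Six} \emph{Generic regularity for the classical obstacle problem in dimension six}, preprint (2026), arXiv:2612.20733.

\end{thebibliography}

\end{document}
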